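\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\h}{\hbar}
\newcommand{\ve}{\varepsilon}
\newcommand{\dbar}{\overline\partial}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}
\title{Partial Density Functions without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
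\begin{document}

\begin{abstract}
We consider the density function of those sections of the $k$-th power of a positive hermitian line bundle that vanish to order $\ve k$ along a submanifold. For a divisor and small $\ve$, Ross and Singer found its complete asymptotic expansion across the boundary of the forbidden region, assuming a circle symmetry. We prove their theorem with no symmetry, for every smooth metric and in every dimension and codimension. For large $\ve$ such an expansion can fail. We show nevertheless that for every $\ve$ below the pseudoeffective threshold the forbidden region has finite perimeter, that the error-function law holds at almost every point of its reduced boundary, and that this law gives the density to second order in $L^1$. As an application we prove edge universality for weighted polynomials on $\CC^d$.
\end{abstract}
\maketitle

\section{Introduction}

A small example shows what one can hope for. Give $\mathcal O(1)\to\PP^2$ the Fubini--Study metric, and consider the forms of degree $k$ that vanish to order at least $\ve k$ at both $[1:0:0]$ and $[0:1:0]$. The sum of the squared pointwise norms of an orthonormal basis is the \emph{partial density function} $\rho_k^\ve$. Monomials are orthogonal, so with $p_i=|Z_i|^2/|Z|^2$ we find the multinomial probability
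\begin{equation}\label{eq:toy}
\frac{\rho_k^\ve}{\rho_k^0}=\sum_{\substack{|\alpha|=k\\ \alpha_0,\alpha_1\le(1-\ve)k}}\binom{k}{\alpha}p^\alpha .
\end{equation}
This tends to $0$ on the \emph{forbidden region} $\{\max(p_0,p_1)>1-\ve\}$ and to $1$ outside its closure. For $\ve<1/2$ the interface consists of two disjoint spheres. The transition across them takes place on the scale $k^{-1/2}$ and has the profile of the error function
\[
\Phi(t)=\frac1{\sqrt{2\pi}}\int_{-\infty}^te^{-s^2/2}\,ds .
\]
For $1/2<\ve<1$ the spheres cross along a torus. There \eqref{eq:toy} tends to the probability that two negatively correlated Gaussian variables are both negative, which is less than $1/4$. So a smooth expansion along the whole interface can be expected only for small $\ve$, and for general $\ve$ some points have to be excluded. In this paper we prove both statements for arbitrary smooth data.\medskip

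Forbidden regions were found by Shiffman--Zelditch \cite{SZ} in the toric case and by Berman \cite{Be1} in general; see also Coman--Marinescu \cite{CM} and Finski \cite{Fi}. These general results do not resolve the interface. Ross--Singer \cite{RS} gave a complete expansion there, with leading term $\Phi$, for a divisor, small $\ve$, and data invariant under a holomorphic circle action near the divisor. Zelditch--Zhou treated more general holomorphic circle actions \cite{ZZ1}, where they record the non-symmetric problem as unsolved, and also spectral subspaces of Toeplitz operators \cite{ZZ2}. Sun \cite{Su} located the forbidden region in higher codimension under a torus symmetry.

Without symmetry, the error-function law is known in dimension one for real-analytic data, by work of Hedenmalm--Wennman \cite{HW1,HW2} and, for polynomial kernels with disconnected droplets, of Cronvall--Wennman \cite{CW}. For polynomial kernels on $\CC^d$ it was conjectured by Molag \cite{Mo}, who proved it for classes of product weights and radial weights.\medskip

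To state the results, let $X$ be a compact connected complex manifold of dimension $d$ and $L$ a line bundle with a smooth positive metric $e^{-\phi}$. Let $Y\subsetneq X$ be a non-empty compact complex submanifold, possibly disconnected. Put $dd^c=\frac i{2\pi}\partial\dbar$, $\omega=dd^c\phi$, $dV=\omega^d/d!$ and $\h=k^{-1/2}$. Lengths and perimeters refer to the metric $\sum\phi_{a\bar b}\,dz_a\,d\bar z_b$, whose volume form is $\pi^ddV$. Let $\cH_k^\ve$ be the space of $s\in H^0(L^k)$ with $\ord_Ys\ge\ve k$. For an orthonormal basis $\{s_\alpha\}$ of it set
\[
K_k^\ve(z,w)=\sum s_\alpha(z)\overline{s_\alpha(w)},\qquad \rho_k^\ve=\sum|s_\alpha|^2e^{-k\phi}.
\]
We omit the superscript when $\ve=0$.

With Lelong numbers normalised by $\nu_0(\log|z|^2)=1$, define
\[
u_\ve=\sup\{u\in \mathrm{PSH}(X,\omega):u\le0,\ \nu_Y(u)\ge\ve\},\qquad S_\ve=\{u_\ve=0\},\qquad H(x)=\sup\{\ve:x\in S_\ve\}.
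\]
The forbidden region is $X\setminus S_\ve=\{H<\ve\}$. Let $\ve_{\max}$ be the supremum of the $\ve$ with $u_\ve\not\equiv-\infty$; beyond it $\cH^\ve_k=0$. Our first theorem is that of Ross--Singer with the symmetry removed, and with $H$ in place of their moment map.

\begin{thm}\label{thm:A}
There is $\ve_0>0$ such that $H$ is smooth and has no critical points on $A=\{0<H<2\ve_0\}$, and there is a smooth function $q(\h,x,s)$ on $[0,1]\times A\times\RR$, of Schwartz class in $s$, such that
\begin{equation}\label{eq:A}
k^{-d}\rho_k^\ve(x)=\int_{-\infty}^{(H(x)-\ve)/\h}q(\h,x,s)\,ds+O(k^{-\infty})\qquad(0<\ve\le\ve_0,\ \ve k\in\mathbb N).
\end{equation}
This holds in every $C^r$ norm on compact subsets of $A$, uniformly in $\ve$. To leading order,
\begin{equation}\label{eq:Alead}
k^{-d}\rho_k^\ve=\Phi\Big(\frac{2(H-\ve)}{\h\,|\nabla H|}\Big)+O(\h).
\end{equation}
Moreover $\rho_k^\ve=O(k^{-\infty})$ on compact subsets of $\{H<\ve\}$, and $\rho_k^\ve=\rho_k+O(k^{-\infty})$ on compact subsets of $\{H>\ve\}$.
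\end{thm}

Here and below, Schwartz bounds are understood to hold for all derivatives in the other variables, locally uniformly. It follows that, up to $O(k^{-\infty})$, the function $k^{-d}\rho^\ve_k$ is smooth on the real blow-up of $X\times[0,1]_\h$ along $H^{-1}(\ve)\times\{0\}$, which is the formulation in \cite{RS}.\medskip

The next two theorems cover the whole range $0<\ve<\ve_{\max}$. Let $\pi\colon\tilde X\to X$ be the blow-up along $Y$, with exceptional divisor $E$. The class $\alpha_\ve=\pi^*L-\ve E$ is big. Let $Z_\ve$ be the union of $Y$ and the image of the non-K\"ahler locus of $\alpha_\ve$. This is a proper analytic subset of $X$, and equals $Y$ when $\alpha_\ve$ is ample.

A \emph{rescaled chart} at a point is obtained by choosing coordinates and a frame in which $\phi=|z|^2+O(|z|^3)$, and then replacing $z$ by $\h z$. Such choices are always made within a family bounded in $C^\infty$.

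\begin{thm}\label{thm:B}
Let $0<\ve<\ve_{\max}$ and $x_k\to x\notin Z_\ve$. Suppose that in rescaled charts at $x_k$ the indicator function of $S_\ve$ converges in $L^1_{loc}$ to that of $\{\re z_1\le0\}$. Then in these charts, locally uniformly,
\[
k^{-d}K_k^\ve(z,w)\to e^{z\cdot\bar w}\,\Phi(-z_1-\bar w_1),\qquad k^{-d}\rho^\ve_k(z)\to\Phi(-2\re z_1).
\]
The same is true along any subsequence of $k$.
\end{thm}

\begin{thm}\label{thm:C}
For every $0<\ve<\ve_{\max}$ the set $S_\ve$ has finite perimeter. Thus Theorem \ref{thm:B} applies at every point of the reduced boundary of $S_\ve$ outside $Z_\ve$, and so almost everywhere for the perimeter measure. Furthermore
\begin{equation}\label{eq:C}
\int_X\big|k^{-d}\rho_k^\ve-\gamma_k\big|\,dV=o(k^{-1/2}),\quad\text{where}\quad\gamma_k(x)=(2k)^d\int_{S_\ve}e^{-2k\dist(x,y)^2}dV(y),
\end{equation}
and
\begin{equation}\label{eq:leak}
\int_{X\setminus S_\ve}\rho_k^\ve\,dV=\frac{\Per(S_\ve)}{2\sqrt{2\pi}\,\pi^d}\,k^{d-1/2}+o(k^{d-1/2}).
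\end{equation}
\end{thm}

The example \eqref{eq:toy} shows that Theorem \ref{thm:A} does not extend to all $\ve$, and that Theorem \ref{thm:B} does not extend to all points of the interface. We do not obtain a rate in Theorem \ref{thm:B}, and we do not know whether it is necessary to exclude $Z_\ve$.\medskip

The proofs run as follows. Ross--Witt Nystr\"om \cite{RW1} constructed a circle action near $Y$ that is Hamiltonian but in general not holomorphic. We observe that a section vanishing to order $j$ has no weights below $j$ for this action. A Wiener--Hopf factorisation then makes the partial Bergman projector almost unitarily equivalent to a circle-invariant one on the normal bundle, and this gives Theorem \ref{thm:A}.

For Theorem \ref{thm:B} we identify the rescaled limit of $u_\ve$ by a Liouville theorem for the homogeneous Monge--Amp\`ere equation. The upper bound for the kernel then follows from the Paley--Wiener argument of Cronvall--Wennman \cite{CW}. The lower bound comes from H\"ormander's estimate, after a modification of the envelope on the scale $\h$ that restores strict positivity. Theorem \ref{thm:C} combines this with a Lipschitz bound for $H$ and a count of sections.

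\section{Partial Bergman kernels}

\subsection{Standard Estimates}
We write $|s|^2_{k\phi}=|s|^2e^{-k\phi}$, and $\|s\|$, $\|s\|_\infty$ for the $L^2$ and supremum norms. The $dV$-measure of a set $B$ is $|B|$. Recall that $\rho_k^\ve(x)$ is the maximum of $|s(x)|^2_{k\phi}$ over unit vectors $s\in\cH_k^\ve$. We also have \cite{BBS,MM,RS}
\begin{equation}\label{eq:standard}
|s(x)|^2_{k\phi}\le Ck^d\!\int_{B(x,\h)}\!|s|_{k\phi}^2dV,\qquad \rho_k=k^d+O(k^{d-1}),\qquad|K_k(x,y)|_{k\phi}\le Ck^de^{-c\dist(x,y)/\h},
\end{equation}
the first for any $s$ holomorphic on the ball. We use the $L^2$ existence theorems in the following forms \cite{De1,De2}. Here $\Ric$ denotes the curvature of the metric that the volume form induces on the anticanonical bundle.
\begin{itemize}
\item[(H)] On a quasi-projective K\"ahler manifold let $\psi$ be a possibly singular weight with $dd^c\psi+\Ric\ge\beta$, where $\beta\ge0$ is a continuous form. If $f$ is a $\dbar$-closed $(0,1)$-form with $I=\int|f|^2_\beta e^{-\psi}dV<\infty$, then $f=\dbar v$ with $\int|v|^2e^{-\psi}dV\le CI$. The constant is absolute.
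\item[(OT)] There are $m_0$ and $C$ such that, whenever $k> m_0$, $u\in\mathrm{PSH}(X,\omega)$ and $u(y)>-\infty$, some $s\in H^0(L^k)$ has $|s(y)|_{k\phi}^2=e^{(k-m_0)u(y)}$ and $\int|s|^2_{k\phi}e^{-(k-m_0)u}dV\le C$.
\end{itemize}
A holomorphic section that is square-integrable near $Y$, for a weight with Lelong number $\lambda$ along $Y$, vanishes there to order greater than $\lambda-d$.

\subsection{Extremal Envelopes}
Each $u_\lambda$ is either identically $-\infty$ or is $\omega$-plurisubharmonic with $\nu_Y(u_\lambda)\ge\lambda$. Taking convex combinations and decreasing limits shows that $\lambda\mapsto u_\lambda(x)$ is concave, non-increasing and left continuous. In particular $S_\lambda=\{H\ge\lambda\}$. By the definition of the envelope,
\begin{equation}\label{eq:BW}
|s|^2_{k\phi}\le\|s\|_\infty^2e^{ku_\lambda}\le Ck^d\|s\|^2e^{ku_\lambda}\qquad(s\in\cH_k^\lambda).
\end{equation}

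\begin{prop}\label{prop:env}
Let $0<\ve<\ve_{\max}$.
\begin{enumerate}
\item On $X\setminus Z_\ve$ the function $u_\ve$ has locally bounded Laplacian, and $(\omega+dd^cu_\ve)^d=1_{S_\ve}\omega^d$.
\item We have $d!\,|S_\ve|=\vol(\alpha_\ve)$, and this is a Lipschitz function of $\ve$.
\item If $x\notin Z_\ve$, there are $\delta>0$ and a function $\kappa$, smooth near $x$ and zero at $x$, with $\omega+dd^c\kappa\ge\delta\omega$ and $\nu_Y(\kappa)\ge\ve+\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
These are known results. Let $s_E$ define $E$, and give $\mathcal O(E)$ a smooth metric with curvature $\theta_E$. Then $\pi^*u_\ve-\ve\log|s_E|^2$ is the largest $(\pi^*\omega-\ve\theta_E)$-plurisubharmonic function below $-\ve\log|s_E|^2$. The competitors are uniformly bounded above, so this obstacle may be truncated near $E$ to a smooth one.

The envelope of a smooth obstacle in a big class has locally bounded Laplacian off the non-K\"ahler locus (\cite{Be2} for rational classes, \cite{DT} in general). Its Monge--Amp\`ere measure is carried by the contact set, on which the Hessian of $u_\ve$ vanishes almost everywhere. Its total mass is the volume of the class \cite{BEGZ}, and the volume is locally Lipschitz on $N^1(\tilde X)_\RR$ \cite[Theorem 2.2.44]{La}. This gives (1) and (2).

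For (3), take a K\"ahler current $T\in\alpha_\ve$ that is smooth near $x$. For small $\delta$, push $T-\delta\theta_E+(\ve+\delta)[E]$ forward to $X$.
\end{proof}

\subsection{Two Bounds}

\begin{lem}\label{lem:count}
Fix $0<\ve<\ve_{\max}$. Then $\dim\cH_k^\ve\le k^d|S_\ve|+O(k^{d-1})$, and
\[
\dim\cH_k^{\ve'}-\dim\cH_k^\ve\le Ck^d(\ve-\ve'+1/k)\quad\text{for }0\le\ve'\le\ve.
\]
\end{lem}
\begin{proof}
We use Okounkov bodies $\Delta(\cdot)$ for a fixed flag on $\tilde X$ \cite{LM}. Choose an ample $A$ such that $\Delta(A)$ contains an open unit cube. The non-zero sections of a line bundle $M$ have exactly $h^0(M)$ distinct valuations $a\in\mathbb Z^d$, and $a+\Delta(A)\subset\Delta(M+A)$ for each of them. The translated cubes are disjoint, so $d!\,h^0(M)\le\vol(M+A)$. Take $M=k\pi^*L-\lceil\ve k\rceil E$. The first claim follows from Proposition \ref{prop:env}(2) and the Lipschitz continuity of the volume.

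For the second, sections of order at least $j$ modulo those of order at least $j+1$ embed in $H^0(E,k\pi^*L-jE)$. This space has dimension $O(k^{d-1})$ uniformly for $0\le j\le\ve k$.
\end{proof}

\begin{lem}\label{lem:interior}
There are $C_0,C,c>0$ such that if $\lambda\ge0$, $R\ge2$ and $B(x,R\h)\subset S_{\lambda+C_0/k}$, then
\[
k^{-d}\rho_k^\lambda(x)\ge1-Ce^{-cR}-C/k.
\]
\end{lem}
\begin{proof}
Fix $m$ with $m\omega+\Ric\ge0$, and put $C_0=m\ve_{\max}+d$. We may assume $k\ge2m$. Let $\psi=k\phi+(k-m)u_{\lambda+C_0/k}$. Then $dd^c\psi+\Ric\ge0$ and $\psi\le k\phi$, with equality on the ball.

Let $e=K_k(\cdot,x)/\rho_k(x)^{1/2}$. Let $\chi$ be a cut-off supported in the ball, equal to $1$ on $B(x,R\h/2)$, with $|\dbar\chi|\le C/\h$. By (H) and \eqref{eq:standard} we can solve $\dbar v=e\,\dbar\chi$ with $\|v\|^2\le\int|v|^2e^{-\psi}dV\le Ce^{-2cR}$. The holomorphic section $s=\chi e-v$ has order greater than $(k-m)(\lambda+C_0/k)-d\ge\lambda k$. Finally $\|s\|\le1+Ce^{-cR}$ and $|s(x)|_{k\phi}\ge\rho_k(x)^{1/2}-Ck^{d/2}e^{-cR}$.
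\end{proof}

\section{The model problem on a half-space}

In this section $z=(z_1,z')\in\CC^d$, $\xi=\re z_1$, $\xi_+=\max(\xi,0)$ and
\[
\Psi_0(z)=|z|^2-2\xi_+^2 .
\]
The Levi form of $\Psi_0$ is $\operatorname{diag}(1_{\xi<0},1,\dots,1)$, and $\Psi_0=|z'|^2-\re z_1^2$ for $\xi\ge0$.

\subsection{A Liouville theorem}
The proof of the next theorem uses second differences, in the manner of Bedford--Taylor \cite{BT}.

\begin{thm}\label{thm:liouville}
Let $G$ be a continuous function on $\CC^d$ with bounded Laplacian and $0\le G\le C\xi_+^2$. Suppose that $\Psi=|z|^2-G$ is plurisubharmonic and that $(dd^c\Psi)^d=0$ on $\{\xi>0\}$. Then $\Psi=\Psi_0$.
\end{thm}
\begin{proof}
Fix $h\in\CC^d$ with $\re h_1=0$. Put
\[
\Psi_h(z)=\tfrac12\big(\Psi(z+h)+\Psi(z-h)\big)-|h|^2,\qquad D=\Psi_h-\Psi=G(z)-\tfrac12\big(G(z+h)+G(z-h)\big).
\]
Then $\Psi_h$ is plurisubharmonic and $D=0$ on $\{\xi=0\}$. If $r=\xi(z)>|h|$, the function $r^{-2}G(z+r\,\cdot)$ and its Laplacian are uniformly bounded on the ball of radius $2$. It is therefore uniformly bounded in $C^{1,1/2}$ on the unit ball, and so
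\[
|D(z)|\le C|h|^{3/2}\xi^{1/2}.
\]
Given $\eta>0$, we thus have $D\le\eta\xi$ on both faces of the slab $\{0\le\xi\le a\}$ for all large $a$.

On the slab, $\Psi$ and $\Psi_h$ both equal $|z|^2+O(1)$; say $\Psi_h\ge-C_a$. For $0<\theta<1$ the plurisubharmonic function
\[
\Psi_h-\eta\xi-\theta(\Psi_h+C_a)
\]
is at most $\Psi$ on the faces, and also at points of the slab with $|z|$ large. By the comparison principle it is at most $\Psi$ on the whole slab. Letting $\theta\to0$, then $a\to\infty$, then $\eta\to0$, gives $D\le0$.

Hence $G$ is convex on each real hyperplane $\{\xi=\mathrm{const}\}$. It is bounded there, so it is constant. For $G=G(\xi)$ the Monge--Amp\`ere equation says that $G''=4$ on $\xi>0$, and $G(0)=G'(0)=0$.
\end{proof}

\subsection{The limiting Hilbert space}
Let $\cF$ be the Fock space of entire functions with $\|f\|^2_\cF=\pi^{-d}\int|f|^2e^{-|z|^2}<\infty$. The Bargmann transform in the first variable,
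\begin{equation}\label{eq:barg}
f(z)=(2/\pi)^{1/4}e^{-z_1^2/2}\int_\RR e^{2tz_1-t^2}a(t,z')\,dt,
\end{equation}
identifies $\cF$ with the $L^2$ functions of $t$ valued in the Fock space of $\CC^{d-1}$. Let $\cF_-$ be the subspace on which $a=0$ for $t>0$. Completing the square shows that its reproducing kernel is
\[
K_-(z,w)=e^{z\cdot\bar w}\,\Phi(-z_1-\bar w_1).
\]
For $d=1$, the first part of the next lemma is in \cite{HH,CW}.

\begin{lem}\label{lem:PW}
\begin{enumerate}
\item If $f\in\cF$ and $|f|^2\le Ce^{\Psi_0}$, then $f\in\cF_-$.
\item The $f\in\cF_-$ for which $|f|^2e^{-\Psi_0}$ decays faster than any power of $|z|$ are dense in $\cF_-$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), for each $z'$ the integral in \eqref{eq:barg} is bounded on $\{\re z_1\ge0\}$. By the Paley--Wiener theorem, $a(t,z')=0$ for $t>0$.

For (2), take finite sums of terms $a(t)P(z')$, with $a\in C_c^\infty(-\infty,0)$ and $P$ a polynomial. Integration by parts bounds the integral by $C_N(1+|z_1|)^{-N}e^{C\xi_-}|P(z')|$, where $\xi_-=\max(-\xi,0)$. On the other hand $|e^{-z_1^2}|e^{-\Psi_0}=e^{-2\xi_-^2-|z'|^2}$.
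\end{proof}

Although $\Psi_0$ is degenerate, it can be made strictly plurisubharmonic at a logarithmic cost.

\begin{lem}\label{lem:weight}
There is a smooth function $\ell$ on $\CC^d$, tending to $-\infty$ at infinity, such that $\ell\ge-C\log(2+|z|)$ and $dd^c(\Psi_0+\ell)\ge c(1+|z|)^{-4}dd^c|z|^2$.
\end{lem}
\begin{proof}
Let $\ell_1$ be smooth on $\CC$ and equal to $|z_1+2|^{-2}-\log|z_1+2|^2$ outside the disc $|z_1+2|<1$. Outside the disc its Levi form is $|z_1+2|^{-4}$, and the disc lies in $\{\xi<0\}$. Take $\ell=\delta\ell_1(z_1)-\frac12\log(1+|z'|^2)$ with $\delta$ small.
\end{proof}

\section{Regularity of the forbidden region}

The function $H$ is the initial velocity of the geodesic ray
\[
w_t(x)=\sup_{\lambda\ge0}\,(u_\lambda(x)+\lambda t),\qquad t\ge0,
\]
studied in \cite{RW2}. We need only that $tH\le w_t\le t\ve_{\max}$, and that $u_\lambda=\inf_{t>0}(w_t-\lambda t)$ by Legendre duality. Rays coming from ample test configurations are $C^{1,1}$ \cite{CTW}. Ours need not be of this kind, so we argue directly. The use of vector fields on $L^*$ is borrowed from Berman \cite{Be2}.

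\begin{lem}\label{lem:ray}
For each $T$, the functions $w_t$ with $0\le t\le T$ are uniformly Lipschitz.
\end{lem}
\begin{proof}
By \eqref{eq:BW}, for every real $j$ and every $s\in H^0(L^k)$ with $\ord_Ys\ge j$,
\begin{equation}\label{eq:BWt}
|s|^2_{k\phi}\le\|s\|^2_\infty e^{kw_t-jt}.
\end{equation}
Regard sections of $L^k$ as functions, homogeneous of degree $k$, on the complement $\mathcal C$ of the zero section in $L^*$. Holomorphic vector fields on $\mathcal C$ that are homogeneous of degree $m$ are the sections of $(T\mathcal C/\CC^*)\otimes L^m$. Fix $m\ge1$ such that this bundle is globally generated, and fix a norm on its sections.

Let $x,y\in X$ be close, and let $\hat x\in\mathcal C$ be a unit vector over $x$. By the implicit function theorem there is such a field $D$, with $\|D\|\le C\dist(x,y)$, whose time-one flow takes $\hat x$ to a unit vector over $y$. The flow through $\hat x$ exists for complex times of modulus less than $2$.

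If $s$ has degree $k$ then $Ds$ has degree $k+m$, and $\ord_YDs\ge\ord_Ys-1$. Cauchy's inequality on balls of radius $c/k$ about unit vectors gives $\|Ds\|_\infty\le Ck\|D\|\|s\|_\infty$. Expand $s$ in a Taylor series along the flow, and apply \eqref{eq:BWt} to each $D^ns$ at $x$. With $C$ depending on $T$, this gives
\begin{align*}
|s(y)|_{k\phi}&\le\|s\|_\infty e^{(kw_t(x)-jt)/2}\sum_{n\ge0}\frac{(C\|D\|)^n}{n!}\,k(k+m)\cdots(k+(n-1)m)\\
&=\|s\|_\infty e^{(kw_t(x)-jt)/2}\,(1-Cm\|D\|)^{-k/m}.
\end{align*}
Suppose $u_\lambda(y)>-\infty$, and take the section $s$ that (OT) provides for $u=u_\lambda$. Then $\|s\|^2_\infty\le Ck^d$, and we may take $j=(k-m_0)\lambda-d$. Taking logarithms and letting $k\to\infty$ gives $u_\lambda(y)+\lambda t\le w_t(x)+C\dist(x,y)$. Now take the supremum over $\lambda$.
\end{proof}

\begin{thm}\label{thm:lip}
The function $H$ is Lipschitz on $X$.
\end{thm}
\begin{proof}
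Write $t=\re\tau$. By Lemma \ref{lem:ray}, $\phi+w_t$ is continuous in $(x,\tau)$. It is a supremum of plurisubharmonic functions, so it is plurisubharmonic.

Work in a chart $\{|z|<2\}$ centred at an arbitrary point, chosen from a bounded family. Let $C_1$ be a Lipschitz constant there for all $w_t$ with $t\le1$. For small $h\in\CC^d$ and $b=C_2|h|$ put
\[
v_t(z)=(1-b)\,w_t(z+h)-C_1|h|(|z|^2+t)\qquad(|z|\le1,\ 0\le t\le1).
\]
If $C_2$ is large then $\phi(z)-(1-b)\phi(z+h)-C_1|h||z|^2$ is plurisubharmonic, and hence so is $\phi+v_t$. Also $v_t\le w_t$ where $|z|=1$ or $t\in\{0,1\}$. Let $\tilde w_t$ be $\max(w_t,v_t)$ where $v_t$ is defined, and $w_t$ elsewhere. Then $\phi+\tilde w_t$ is plurisubharmonic on $X\times\{\re\tau>0\}$, while $\tilde w_0=0$ and $\tilde w_t\le w_t+C$.

Put $\lambda=(1-b)H(h)-C_1|h|$. It is enough to show that $H(0)\ge\lambda$, so assume $\lambda>0$. At $z=0$ we have $\tilde w_t\ge\lambda t$ for $t\le1$, and hence for all $t$ by convexity. So $\tilde u=\inf_{t>0}(\tilde w_t-\lambda t)$ vanishes at $z=0$. It is $\omega$-plurisubharmonic by Kiselman's minimum principle \cite{Ki}, and it satisfies $\tilde u\le0$ and $\tilde u\le u_\lambda+C$. Thus $\tilde u$ is a competitor for $u_\lambda$, and $u_\lambda(0)=0$.
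\end{proof}

\begin{cor}\label{cor:per}
For $0<\ve<\ve_{\max}$ the set $S_\ve$ has finite perimeter, and $|\{\dist(\cdot,\partial S_\ve)\le r\}|\le Cr$ for all $r>0$.
\end{cor}
\begin{proof}
Proposition \ref{prop:env}(2) gives $|\{|H-\ve|\le r\}|\le Cr$. As $H$ is Lipschitz and equals $\ve$ on $\partial S_\ve$, the second claim follows. The functions $\min(1,(H-\ve+r)_+/r)$ tend to $1_{S_\ve}$ as $r\to0$, and their gradients are bounded in $L^1$. This proves the first.
\end{proof}

\section{Reduction to a circle-invariant model}\label{sec:model}

Let $p\colon N\to Y$ be the normal bundle. A section $f$ of $p^*L^k$ has \emph{weight} $n$ if $f(e^{i\theta}y)=e^{in\theta}f(y)$. We shall build an almost isometric map from holomorphic sections on $N$ to holomorphic sections on $X$. It will carry the weights below $j$ onto the orthogonal complement of $\cH_k^{j/k}$.

\subsection{The canonical tubular neighbourhood}
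Let $\mathbb D$ be the closed unit disc, with coordinate $\tau$. Let $\mathcal X$ be the blow-up of $X\times\mathbb D$ along $Y\times\{0\}$, and $\pi_X\colon\mathcal X\to X$ the projection. The fibre over $\tau=0$ contains $N$, on which $\pi_X=p$. The action $(x,\tau)\mapsto(x,e^{-i\theta}\tau)$ lifts to $\mathcal X$ and rotates the fibres of $N$ by $e^{i\theta}$. We use the following result; see Theorem 1.2 of \cite{RW1} and the discussion after it.

\begin{thm}[Ross--Witt Nystr\"om]
There are an invariant neighbourhood $\mathcal V$ of the proper transform of $Y\times\mathbb D$, and a smooth invariant function $F$ on $\mathcal V$ that vanishes for $|\tau|=1$, with the following properties. The form $\Omega=\pi_X^*\omega+dd^cF$ is K\"ahler on each fibre $\mathcal V_\tau$, and $\Omega^{d+1}=0$. The kernel of $\Omega$ foliates $\mathcal V$ by holomorphic discs $\tau\mapsto T_\tau(y)$, where $y\in U:=\mathcal V_0\subset N$. Here $T_0$ is the identity, and each $T_\tau\colon U\to\mathcal V_\tau$ is a symplectomorphism.
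\end{thm}

Give $\pi_X^*L$ the weight $\phi+F$. Its restriction to $U$ is an invariant strictly plurisubharmonic weight $\phi_0$ on $p^*L$. The Chern connection is flat on each leaf, so parallel transport along the leaves lifts $T_\tau$ to a unitary map of line bundles. This lift preserves the connections, because the leaves are tangent to the kernel of the curvature.

We use $T_1$ to identify $U$ with a neighbourhood of $Y$ in $X$. The identification respects the hermitian line bundles, their connections and the volume forms. It need not respect the complex structures.

\begin{lem}\label{lem:weights}
If $s\in H^0(X,L^k)$ and $\ord_Ys\ge j$, then the smooth section $s|_U$ has no components of weight less than $j$.
\end{lem}
\begin{proof}
Let $f(\tau,y)$ be the value of $\pi_X^*s$ at $T_\tau(y)$, transported back to $y$ along the leaf. It is holomorphic in $\tau$, since parallel sections along a leaf are holomorphic. It is $O(|\tau|^j)$, since $\pi_XT_0(y)\in Y$. Invariance gives $f(1,e^{i\theta}y)=f(e^{i\theta},y)$, so the Fourier series of the left side involves only $e^{in\theta}$ with $n\ge j$.
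\end{proof}

\subsection{The model}
Fix a hermitian metric on $N$. For small $c>0$ and every $M>0$, the curvature of
\[
\phi_1=p^*\phi+c\log(1+M|y|^2)-C
\]
extends to a K\"ahler form on $\PP(N\oplus\CC)$. Choose $C$, and then $M$, so that $\phi_1<\phi_0$ on $Y$ and $\phi_1>\phi_0$ on a small sphere bundle. A regularised maximum then gives an invariant strictly plurisubharmonic weight on $N$ that equals $\phi_0$ near $Y$ and $\phi_1$ outside a compact set. We denote it again by $\phi_0$. Its moment map
\[
\mu(y)=\tfrac d{dt}\big|_{t=0}\,\phi_0(e^{t/2}y)
\]
vanishes on $Y$, and has positive derivative along each ray off $Y$.

Fix a small $\ve_1>0$, with $\alpha_{\ve}$ ample for $0<\ve\le\ve_1$. Shrink $U$ to $\{\mu<4\ve_1\}$, on which the weight has not been changed, and put $K=\{\mu\le3\ve_1\}$.

Define $L^2(N)$ using $k\phi_0$ and the volume form $(dd^c\phi_0)^d/d!$. Let $\Pi_0$ and $\Pi$ be the Bergman projectors of $L^2(N)$ and $L^2(X)$. Let $Q_j$ be the projector of $L^2(N)$ onto the weights less than $j$; it commutes with $\Pi_0$. From now on $1\le j\le\ve_1k+1$, and estimates are uniform in $j$.

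The range $\cE_j$ of $Q_j\Pi_0$ consists of all holomorphic sections that are polynomials of degree less than $j$ on the fibres. Taking leading terms along $Y$ shows that
\begin{equation}\label{eq:dim}
\operatorname{codim}\cH_k^{j/k}\le\dim\cE_j<\infty.
\end{equation}
If $v$ is holomorphic of weight $n\le\ve_1k$, then $\frac d{dt}\log|v(e^{t/2}y)|^2_{k\phi_0}=n-k\mu$. This is at most $-\ve_1k/2$ once $\mu\ge3\ve_1/2$. Using the submean inequality on $\{\mu=3\ve_1/2\}$, the finiteness of the volume and the orthogonality of different weights, we obtain
\begin{equation}\label{eq:conc}
\|v\|_{L^2(\mu\ge2\ve_1)}=O(\h^\infty)\|v\|\qquad(v\in\cE_j).
\end{equation}

\subsection{A Wiener--Hopf factorisation}
We use the \emph{admissible} operators of Appendix \ref{app:calc} and their principal symbols $\sigma$. Both $\Pi$ and $\Pi_0$ are admissible over $U$.

\begin{prop}\label{prop:W}
There is a smooth function $c(\h,y)$, supported in a fixed compact subset of $U$ and having only weights $\le0$, such that $W=\Pi\,c\,\Pi_0\colon L^2(N)\to L^2(X)$ has the following properties. For every $r$,
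\begin{enumerate}
\item $\h^{-r}(W^*W-\Pi_0)$ is admissible near $K$;
\item $\h^{-r}(WW^*-\Pi)$ is admissible over the interior of $K$.
\end{enumerate}
\end{prop}
\begin{proof}
For a real smooth function $f$ near $K$, let $f_-$ be the sum of its components of negative weight and half its component of weight zero. Then $f_-$ is smooth and $f=f_-+\overline{f_-}$. We construct functions $c_0,c_1,\dots$ near $K$ with only weights $\le0$, and extend each one to $U$ using an invariant cut-off.

By Lemma \ref{lem:calc}, $\sigma(\Pi_0)\sigma(\Pi)\sigma(\Pi_0)=g\,\sigma(\Pi_0)$ with $g>0$. Put $c_0=\exp(-(\log g)_-)$, so that $|c_0|^2g=1$. Let $W_r=\Pi(\sum_{i<r}\h^ic_i)\Pi_0$, and suppose that
\[
W_r^*W_r-\Pi_0=\h^rA
\]
with $A$ admissible near $K$. This is so for $r=1$. As $A=A^*=\Pi_0A\Pi_0$, we have $\sigma(A)=\alpha\,\sigma(\Pi_0)$ with $\alpha$ real. Set $c_r=-c_0\alpha_-$. Then $\alpha+g(\bar c_0c_r+\bar c_rc_0)=0$, which is the statement for $r+1$. A Borel sum $c\sim\sum\h^rc_r$, formed using cut-offs in $\h$ only, satisfies (1).

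Now let $B=\Pi-WW^*$. Then $B=\Pi B\Pi$ and $B^2-B=W(W^*W-\Pi_0)W^*$. Hence $\sigma(B)=\alpha\,\sigma(\Pi)$ with $\alpha^2=\alpha$. Since $\sigma(W)\ne0$ at each point of $K$, we have $\alpha=0$. Iterating $B=B^2+O(\h^\infty)$ gives (2).
\end{proof}

\begin{cor}\label{cor:W}
Let $f_x=W^*K_k(\cdot,x)$, using a unit frame at $x$. Then, uniformly on $X$,
\[
\rho_k(x)-\rho_k^{j/k}(x)=\|Q_jf_x\|^2+O(\h^\infty).
\]
The right side is $O(\h^\infty)$ outside $\{\mu<5\ve_1/2\}$. Also $\|f_x\|^2=\rho_k(x)+O(\h^\infty)$, locally uniformly in the interior of $K$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:W}(1), the operator $1_K(W^*W-\Pi_0)$ has Hilbert--Schmidt norm $O(\h^\infty)$. With \eqref{eq:conc}, this gives $\|Wv\|=(1+O(\h^\infty))\|v\|$ for $v\in\cE_j$.

For such $v$ the section $cv$ has only weights less than $j$. By Lemma \ref{lem:weights}, $Wv=\Pi(cv)$ is therefore \emph{exactly} orthogonal to $\cH_k^{j/k}$. By \eqref{eq:dim}, for large $k$ the space $W\cE_j$ is the whole orthogonal complement of $\cH_k^{j/k}$ in $H^0(L^k)$. The projector onto this complement is thus $WQ_jW^*+O(\h^\infty)$ in operator norm, which is the first claim.

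The second follows from $\|Q_jf_x\|=\sup_{v\in\cE_j}|\Pi(cv)(x)|_{k\phi}/\|v\|$, together with \eqref{eq:conc} and the decay of $K_k$. The third is Proposition \ref{prop:W}(2).
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
In this proof norms are taken with respect to $k^ddV$, so that the reproducing kernel is $k^{-d}K_k^\ve$. In the rescaled charts $k^ddV$ tends to $\pi^{-d}$ times Lebesgue measure, and $k\phi\to|z|^2$ in $C^2_{loc}$. Write $B_R=\{|z|<R\}$.\smallskip

\emph{Step 1: the envelope.} Let $G_k=-ku_\ve$ in the rescaled chart. It is non-negative, and by Proposition \ref{prop:env} it satisfies $|\Delta G_k|\le C$ on $B_{c/\h}$. Harnack's inequality therefore gives $G_k(z)\le C|z-z_0|^2$ whenever $G_k(z_0)=0$, with $z,z_0$ in a fixed ball and $k$ large. The constant does not depend on the ball.

By hypothesis, every point of $\{\xi\le0\}$ is a limit of zeros of $G_k$. So the $G_k$ are precompact in $C^1_{loc}$, and any limit $G$ has bounded Laplacian and satisfies $0\le G\le C\xi_+^2$. The function $|z|^2-G$ is plurisubharmonic. Its Monge--Amp\`ere measure vanishes on $\{\xi>0\}$, by Proposition \ref{prop:env}(1) and continuity under locally uniform limits. Theorem \ref{thm:liouville} now shows that
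\begin{equation}\label{eq:conv}
k(\phi+u_\ve)\to\Psi_0\quad\text{locally uniformly.}
\end{equation}

\emph{Step 2: the upper bound.} Fix $z_0$, and let $s_k\in\cH_k^\ve$ be unit vectors with $|s_k(z_0)|^2=k^{-d}K_k^\ve(z_0,z_0)$. By \eqref{eq:BW} they form a normal family. Any limit $f$ has $\|f\|_\cF\le1$ and $|f|^2\le Ce^{\Psi_0}$, so $f\in\cF_-$ by Lemma \ref{lem:PW}. Hence
\[
\limsup k^{-d}K_k^\ve(z_0,z_0)\le K_-(z_0,z_0).
\]

\emph{Step 3: the lower bound.} Take $\kappa$ and $\delta$ from Proposition \ref{prop:env}(3). Fix $m$ with $m\delta\ge d$ and $m\delta\omega+\Ric\ge0$, and put
\[
\psi_k=k\phi+(k-m)u_\ve+m\kappa .
\]
Then $dd^c\psi_k+\Ric\ge0$, $\psi_k\le k\phi+C$ and $\nu_Y(\psi_k)\ge\ve k+d$. By \eqref{eq:conv}, $\psi_k\to\Psi_0$ locally uniformly in the rescaled charts.

Let $\ell$ be as in Lemma \ref{lem:weight}, and let $R>|z_0|+2$. Choose $M\ge0$ with $\ell+M\ge1$ on $B_{3R}$. Then choose $R'>3R$ with $\ell+M\le-1$ near $\partial B_{R'}$. Define
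\[
\tilde\psi_k=\max(\Psi_0+\ell,\ \psi_k-M)\ \text{ on }B_{R'},\qquad\tilde\psi_k=\psi_k-M\ \text{ elsewhere}.
\]
For large $k$ the two formulas agree near $\partial B_{R'}$, and $\tilde\psi_k=\Psi_0+\ell$ on $B_{3R}$. In the rescaled chart $\Ric=O(1/k)$. So for large $k$ the current $dd^c\tilde\psi_k+\Ric$ is non-negative on $X$, and is at least $c(1+|z|)^{-4}dd^c|z|^2$ on $B_{3R}$. Moreover $\tilde\psi_k\le k\phi+C$ for large $k$. The constants $c$ and $C$ are independent of $R$.

Let $f\neq0$ be as in Lemma \ref{lem:PW}(2). Let $0\le\chi\le1$ be supported in $B_{2R}$ and equal to $1$ on $B_R$, with $|\dbar\chi|\le C$. By (H) we can solve $\dbar v=f\dbar\chi$ on $X$ with
\[
\|v\|^2\le C\int|v|^2e^{-\tilde\psi_k}k^ddV\le C\int_{|z|\ge R}(1+|z|)^4|f|^2e^{-\Psi_0-\ell}=:\eta(R)^2 .
\]
Since $e^{-\ell}$ grows polynomially, $\eta(R)\to0$ as $R\to\infty$. The holomorphic section $s=\chi f-v$ lies in $\cH_k^\ve$, because $\nu_Y(\tilde\psi_k)\ge\ve k+d$. As $v$ is holomorphic on $B_R$, we have $|v(z_0)|\le C_{z_0}\eta(R)$. Thus
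\[
\liminf_{k\to\infty}k^{-d}K_k^\ve(z_0,z_0)\ge\frac{(|f(z_0)|-C_{z_0}\eta(R))_+^2}{(\|f\|_\cF+\eta(R))^2}.
\]
Letting $R\to\infty$ and taking the supremum over $f$ gives the lower bound $K_-(z_0,z_0)$.\smallskip

Finally, the functions $k^{-d}K_k^\ve(z,w)$ are locally bounded and holomorphic in $(z,\bar w)$. Every limit agrees with $K_-$ on the diagonal, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We keep the notation of Section \ref{sec:model}. Let $\beta$ be the function that Lemma \ref{lem:packet} associates to $W$, and put $q(\h,x,s)=\re\beta(\h,x,-s)$. That lemma and Corollary \ref{cor:W} give
\begin{equation}\label{eq:Amu}
k^{-d}\rho_k^{j/k}(x)=\int_{-\infty}^{(\mu(x)-j/k)/\h}q\,ds+O(\h^\infty),\qquad k^{-d}\rho_k(x)=\int_\RR q\,ds+O(\h^\infty),
\end{equation}
locally uniformly on $\{0<\mu<3\ve_1\}$. Also $\rho_k^{j/k}=\rho_k+O(\h^\infty)$ outside $\{\mu<5\ve_1/2\}$. Every derivative of each side is bounded by a power of $k$, so by interpolation these estimates hold in every $C^r$.

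Let $0<\lambda<\ve_1$. By what we have just shown, $k^{-d}\rho_k^\lambda$ tends to $0$ on $\{0<\mu<\lambda\}$ and to $1$ outside $\{\mu\le\lambda\}$. By \eqref{eq:BW}, Lemma \ref{lem:interior} and the continuity of $H$, it tends to $0$ on $\{H<\lambda\}$ and to $1$ on $\{H>\lambda\}$. Therefore $\{H<\ve_1\}=\{\mu<\ve_1\}$ and $H=\mu$ on this set, as is also shown in \cite{RW1}. Take $\ve_0=\ve_1/2$. Together with \eqref{eq:BW}, this proves everything except \eqref{eq:Alead}.

For that, fix $x\in A$ and apply Theorem \ref{thm:B} at $x$ with $\ve=H(x)$. At the point $z=(t,0,\dots,0)$ of the rescaled chart, $(H-\ve)/\h\to-t|\nabla H(x)|$. Comparison with \eqref{eq:Amu} for $j=\lceil\ve k\rceil$ gives
\[
\int_{-\infty}^\zeta q(0,x,s)\,ds=\Phi\big(2\zeta/|\nabla H(x)|\big)\quad\text{for all }\zeta\in\RR.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Write $S=S_\ve$, which has finite perimeter by Corollary \ref{cor:per}. By De Giorgi's theorem \cite{AFP}, its perimeter measure $P$ is the $(2d-1)$-dimensional Hausdorff measure on the reduced boundary $\partial^*S$, and at each point of $\partial^*S$ the dilates of $S$ converge to a half-space. In particular $P(Z_\ve)=0$. This proves the first assertions.

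Fix $\eta>0$, and put $\ve'=\ve-\eta\h$ and $e_k=(\gamma_k-k^{-d}\rho_k^{\ve'})_+$. We claim that
\begin{equation}\label{eq:claim}
\int_Xe_k\,dV=o(\h).
\end{equation}
The Gaussian in the definition of $\gamma_k$ has total mass $1+O(1/k)$. Let $r(x)=\dist(x,\partial S)/\h$. Where $r\ge2$ we have $e_k\le Ce^{-cr}+C/k$: this follows from Lemma \ref{lem:interior} on $S$, and from the decay of the Gaussian off $S$. By Corollary \ref{cor:per}, for $R\ge2$ the set $\{r\ge R\}$ contributes at most $CRe^{-cR}\h+C/k$ to \eqref{eq:claim}. The remaining set $\{r<R\}$ has measure at most $CR\h$.

Let $\theta\in(0,1)$ be small in terms of $\eta$. By Egorov's theorem there is a compact $\Gamma\subset\partial^*S\setminus Z_\ve$, with $P(X\setminus\Gamma)$ as small as we like, on which the convergence to half-spaces is uniform. For $x\in\{r<R\}$ put $B=B(x,2R\h)$. At least one of the following holds.
\begin{enumerate}
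\item \emph{$B$ meets $\Gamma$.} Theorem \ref{thm:B} applies to any convergent sequence of centres in $\Gamma$, and in the same charts $\gamma_k\to\Phi(-2\re z_1)$ locally uniformly. Since $\rho_k^{\ve'}\ge\rho_k^\ve$, it follows that $e_k\to0$ uniformly over such $x$.
\item \emph{$P(B\setminus\Gamma)\ge\theta\h^{2d-1}$.} By Fubini's theorem, these $x$ form a set of measure at most $CR^{2d}\h P(X\setminus\Gamma)/\theta$.
\item \emph{$P(B)<\theta\h^{2d-1}$.} By the relative isoperimetric inequality, one of $B\cap S$ and $B\setminus S$ has measure at most $C\theta\h^{2d}$. In the first case $\gamma_k(x)\le C\theta+Ce^{-R^2}$. In the second, every point of $B(x,R\h)$ lies within $C\theta^{1/(2d)}\h$ of $S$. Theorem \ref{thm:lip} then gives $H\ge\ve-\eta\h/2$ on that ball, so $e_k(x)\le Ce^{-cR}+C/k$ by Lemma \ref{lem:interior}.
\end{enumerate}
Altogether,
\[
\limsup_{k\to\infty}\h^{-1}\int_Xe_k\,dV\le CRe^{-cR}+CR\theta+CR^{2d}P(X\setminus\Gamma)/\theta .
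\]
Letting $P(X\setminus\Gamma)\to0$, then $\theta\to0$, then $R\to\infty$, proves \eqref{eq:claim}.

By Lemma \ref{lem:count}, $\int k^{-d}(\rho_k^{\ve'}-\rho_k^\ve)\,dV\le C\eta\h+C/k$. As $\eta$ is arbitrary, the negative part of $k^{-d}\rho_k^\ve-\gamma_k$ has integral $o(\h)$. The same lemma gives
\[
\int_X(k^{-d}\rho_k^\ve-\gamma_k)\,dV=k^{-d}\dim\cH_k^\ve-|S|+O(1/k)\le C/k .
\]
So the positive part also has integral $o(\h)$, and \eqref{eq:C} follows.

For \eqref{eq:leak}, write
\[
\int_{X\setminus S}\gamma_k\,dV=\tfrac12(2k)^d\iint|1_S(x)-1_S(y)|\,e^{-2k\dist(x,y)^2}dV(x)\,dV(y).
\]
Localise to charts and put $y=x+\h v$. Since $1_S$ has bounded variation, the measures $\h^{-1}|1_S(x+\h v)-1_S(x)|\,dx$ have mass $O(|v|)$ and converge weakly to $|\partial_v1_S|$. By dominated convergence, the displayed integral divided by $\h$ tends to
\[
\frac{\Per(S)}{2\pi^d}\int_{\CC^d}\Big(\frac2\pi\Big)^de^{-2|v|^2}|\re v_1|\,dv=\frac{\Per(S)}{2\sqrt{2\pi}\,\pi^d}.\qedhere
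\]
\end{proof}

\section{An Application}

Let $Q$ be a $C^2$ function on $\CC^d$ with $\liminf_{|z|\to\infty}Q(z)/\log|z|^2>1$. Let $\check Q$ be the largest plurisubharmonic minorant of $Q$ that is at most $\log(1+|z|^2)+O(1)$, and put $S=\{\check Q=Q\}$. Let $\mathcal K_k$ be the reproducing kernel of the space of functions $Pe^{-kQ/2}$, with $P$ a polynomial of degree less than $k$, for $\pi^{-d}$ times Lebesgue measure.

\begin{thm}
Suppose that $dd^cQ(x)>0$ and that the dilates of $S$ about $x$ converge in $L^1_{loc}$ to a half-space. Choose $\Lambda\in GL_d(\CC)$ that maps $\{\re z_1\le0\}$ to this half-space, and for which $Q(x+\Lambda z)$ has Levi form the identity at $z=0$. Then there are unimodular functions $c_k$ such that, locally uniformly,
\[
k^{-d}|\det\Lambda|^2\,c_k(z)\overline{c_k(w)}\,\mathcal K_k(x+\h\Lambda z,x+\h\Lambda w)\to e^{z\cdot\bar w-|z|^2/2-|w|^2/2}\,\Phi(-z_1-\bar w_1).
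\]
\end{thm}

The hypothesis holds at every edge point when $Q$ is strictly plurisubharmonic and the droplet, which differs from $S$ by a null set, has smooth boundary. After a unitary change of $z$ this gives Conjecture 2 of Molag \cite{Mo}, with coordinates normalised by the Levi form as in the bulk limit stated there.

\begin{proof}
Subtracting the real part of a holomorphic quadratic polynomial from $Q$ is a change of frame, which accounts for $c_k$. After it, $kQ(x+\h\Lambda z)\to|z|^2$ in $C^2_{loc}$.

By Berman \cite{Be3}, $\check Q$ is locally $C^{1,1}$, its Monge--Amp\`ere measure is $1_S(dd^cQ)^d$, and $|P|^2\le Ck^d\|Pe^{-kQ/2}\|^2e^{k\check Q}$. Steps 1 and 2 of the proof of Theorem \ref{thm:B} use nothing more, so they apply with $\check Q-Q$ in place of $u_\ve$.

In Step 3 we have $\Ric=0$, and we take $\psi_k=k\check Q$. The entire function $s$ constructed there satisfies $\int|s|^2(1+|z|^2)^{-k}<\infty$ in the original coordinates. It is therefore a polynomial of degree less than $k$.
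\end{proof}

\appendix

\section{Admissible Operators}\label{app:calc}

We collect here the operator calculus used in Section \ref{sec:model}. It is a variant of those of Ma--Marinescu \cite{MM} and Charles \cite{Ch}. Fix a Riemannian metric on $U$. For nearby points, let $\mathcal P(x,y)\colon L^k_y\to L^k_x$ be parallel transport along the geodesic.

\begin{dfn}
Consider a family $A=A_k$ of integral operators between the spaces $L^2(X)$ and $L^2(N)$, with norms bounded by a power of $k$. It is \emph{admissible} over an open set $U'\subset U$ if the following hold for small $r>0$, locally uniformly for $x\in U'$. The kernels $A(x,\cdot)$ and $A(\cdot,x)$ are $O(\h^\infty)$ in $L^2$ outside $B(x,r)$. For $y=\exp_x(\h\xi)\in B(x,r)$,
\[
A(x,y)=k^d\,\mathcal P(x,y)\,a(\h,x,\xi)+O(\h^\infty),
\]
where $a$ is smooth up to $\h=0$ and is Schwartz in $\xi\in T_xU$.
\end{dfn}

Give the trivial line bundle over $T_xU$ the connection of constant curvature $\omega_x$, in the radial gauge. Let $\mathcal P_x$ be its parallel transport along segments. The \emph{principal symbol} $\sigma(A)$ at $x$ is the operator on $L^2(T_xU)$ with kernel $\mathcal P_x(\xi,\eta)\,a(0,x,\eta-\xi)$. It commutes with the magnetic translations, that is, with the lifts of translations that preserve the connection. If $\sigma(A)\equiv0$ then $\h^{-1}A$ is admissible.

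\begin{lem}\label{lem:calc}
\begin{enumerate}
\item Admissible operators are closed under products, adjoints, and multiplication by smooth functions of $(\h,x)$ with compact support in $U$. The symbol respects these operations.
\item The projectors $\Pi$ and $\Pi_0$ are admissible over $U$. Their symbols are the projectors onto the Fock spaces of the two complex structures on $T_xU$.
\item If $A=\Pi A\Pi$ is admissible then $\sigma(A)=\alpha\,\sigma(\Pi)$ for a smooth function $\alpha$. The same holds for $\Pi_0$.
\item We have $\sigma(\Pi_0)\sigma(\Pi)\sigma(\Pi_0)=g\,\sigma(\Pi_0)$, with $g$ smooth and positive.
\end{enumerate}
\end{lem}
\begin{proof}
Call a function defined for $|\h\xi|\le r$ \emph{tame} if it is smooth up to $\h=0$ and each of its derivatives is bounded by a polynomial in $\xi$. If $F(x,\xi)$ is smooth and vanishes to order $m$ at $\xi=0$, then $\h^{-m}F(x,\h\xi)$ is tame, by Taylor's formula.

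(1) In $\int A(x,y)B(y,z)\,dV(y)$ put $y=\exp_x\h\eta$ and $z=\exp_x\h\xi$. Cut-offs in $\h\eta$ and $\h\xi$ may be inserted at a cost of $O(\h^\infty)$. The vector $\xi'=\h^{-1}\exp_y^{-1}z$ is tame in $(\xi,\eta)$, equals $\xi-\eta$ at $\h=0$, and satisfies $|\xi'|\ge c|\xi-\eta|$.

The flux of $\omega$ through the triangle $xyz$ vanishes to second order at $y=z=x$. So the holonomy of $L^k$ around the triangle is $e^{i\Theta}$, where $\Theta$ is real and tame and takes its constant-curvature value at $\h=0$. The integrand $e^{i\Theta}a(\h,x,\eta)b(\h,y,\xi')$ is thus Schwartz in $(\xi,\eta)$, and integration in $\eta$ gives the claim for products. Adjoints are treated in the same way, and multiplication is clear.

(2) By \cite{BBS}, near the diagonal the Bergman kernel is $k^d\mathcal Pe^{k\Theta(x,y)}b(\h,x,y)+O(\h^\infty)$. Here $b$ and $\Theta$ are smooth, $b(0,x,x)=1$, and $\Theta=-\frac12\dist^2+O(\dist^3)$ for the relevant K\"ahler metric. Away from the diagonal the kernel is $O(\h^\infty)$ in $L^2$. This gives the claim for $\Pi$. The proof in \cite{BBS} consists of a local construction and the estimate (H). It therefore applies on compact subsets of $N$, which is quasi-projective and has bounded Ricci curvature; see also \cite{HM}.

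(3) The magnetic translations act irreducibly on a Fock space, so this is Schur's lemma. The multiple is $\alpha(x)=a(0,x,0)$.

(4) The existence of $g$ follows in the same way. In the radial gauge each of the two Fock spaces contains a positive Gaussian. They are therefore not orthogonal, and $g>0$.
\end{proof}

\section{The Weights of a Wave Packet}

The following lemma plays the part that the Euler--Maclaurin formula and Laplace's method play in \cite{RS}. Fourier analysis along the orbit is also the approach of \cite{ZZ1}.

\begin{lem}\label{lem:packet}
Let $W\colon L^2(N)\to L^2(X)$ be admissible over $U$, and put $f_x=\overline{W(x,\cdot)}$. There is a smooth function $\beta(\h,x,s)$, Schwartz in $s$, such that
\[
k^{-d}\|Q_jf_x\|^2-k^{-d}\|Q_0f_x\|^2=\int_{-\infty}^{\h(j-k\mu(x))}\beta\,ds+O(\h^\infty),\qquad k^{-d}\|f_x\|^2=\int_\RR\beta\,ds+O(\h^\infty).
\]
This is uniform for $x$ in compact subsets of $U\setminus Y$ and $0\le j\le Ck$. If $W=W\Pi_0$, then $Q_0f_x=0$.
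\end{lem}
\begin{proof}
Let $(R_\theta f)(y)=f(e^{i\theta}y)$. Along an orbit the covariant derivative is $\partial_\theta-ik\mu$. So $(R_\theta f)(y)$ is $e^{ik\theta\mu(y)}$ times the parallel transport of $f(e^{i\theta}y)$ back to $y$.

The action is free off $Y$. Hence for $\theta\in[-\pi,\pi]$ bounded away from $0$ we have $\langle R_\theta f_x,f_x\rangle=O(\h^\infty)$. For small $\theta$ put
\[
\theta=\h\tau,\qquad y=\exp_x\h\xi,\qquad e^{i\theta}y=\exp_x\h\xi'.
\]
Then $\xi'$ is tame in $(\xi,\tau)$, and freeness gives $|\tau|\le C(|\xi|+|\xi'|)$. The real function $k\theta(\mu(y)-\mu(x))$ is tame, and so is the phase of the holonomy around the loop $x\to y\to e^{i\theta}y\to x$. Insert cut-offs in $\h\xi$ and $\h\tau$ and integrate in $\xi$, as in Lemma \ref{lem:calc}. This gives
\[
\langle R_\theta f_x,f_x\rangle=k^de^{ik\theta\mu(x)}\,b(\h,x,\theta/\h)+O(\h^\infty)\qquad(|\theta|\le\pi),
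\]
where $b(\h,x,\tau)$ is smooth, Schwartz in $\tau$, and zero for $|\h\tau|\ge1$. Define
\[
\beta(\h,x,s)=\frac1{2\pi}\int_\RR b(\h,x,\tau)\,\frac{i\h\tau}{1-e^{-i\h\tau}}\,e^{-is\tau}\,d\tau .
\]
This function is smooth and Schwartz in $s$, and $\int\beta\,ds=b(\h,x,0)$. The second formula follows.

Put $s_n=\h(n-k\mu(x))$. Up to $O(\h^\infty)$, the squared norm of the weight $n$ component of $f_x$ is
\[
\frac1{2\pi}\int_{-\pi}^\pi e^{-in\theta}\langle R_\theta f_x,f_x\rangle\,d\theta=\frac{k^d\h}{2\pi}\int_\RR b\,e^{-is_n\tau}d\tau=k^d\int_{s_n}^{s_{n+1}}\beta\,ds .
\]
Sum over $0\le n<j$. The integral of $\beta$ up to $s_0=-\mu(x)/\h$ is $O(\h^\infty)$, so the first formula follows. The last claim holds because holomorphic sections on $N$ have no negative weights.
\end{proof}

\end{document}
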